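\documentclass[reqno,11pt]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\X}{\mathscr X}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\allowdisplaybreaks

\begin{document}

\title[Sustained oscillations in spatiotemporal Hawkes processes]{Sustained oscillations in spatiotemporal Hawkes processes with a finite-range connectivity structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hawkes networks are known to oscillate in the mean-field limit. We prove that no such limit is needed. We consider an inhibitory graphon Hawkes process on $\R^d$ with exponential link, constant drive, finite interaction range and a symmetric memory kernel. If $d\geq3$ and the drive is large, the process has a version whose mean event rate is a nonconstant periodic function of time. On a torus, its stationary version has a macroscopic rhythm that stays coherent for a time at least proportional to the volume. If $d\leq2$, no initial history leads to sustained oscillations. The proofs use an exact representation of the stationary process as a Gibbs point process in which time acts as a continuous spin. Finally, for every $d\geq3$ we construct a translation-invariant interacting particle system on $\Z^d$ with finitely many states, finite range and strictly positive rates whose law is periodic in time. The existence of such a system has been an open problem.
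\end{abstract}

\maketitle

\section{Introduction}

Many systems that are modeled by Hawkes processes are rhythmic. The standard example is a cortical network, where single neurons fire irregularly while the population activity oscillates. A classical explanation is delayed inhibition (\cite{BH}): a burst of events suppresses activity for a while, after which the next burst occurs. Since events are random, the timing of the bursts drifts. A rhythm can therefore last only if the interaction keeps distant parts of the network in phase.

The probabilistic literature on large Hawkes systems has two main branches. In the first, the interaction is fixed and the space may be infinite. This covers general mark spaces (\cite{Mas}), countable networks (\cite{DFH,GL}), and the graphon Hawkes process of Baars, Laeven and Mandjes \cite{BLM}. For nonlinear models, the large-time theory here mostly rests on a contraction condition going back to \cite{BM}, under which the process becomes stationary. In the second branch, the number of neighbors tends to infinity while each interaction vanishes. The limiting intensity is deterministic and can be periodic (\cite{DL,DLP}), but the approximation holds on restricted time scales; see \cite{AN} for polynomial time scales in a stable regime. Neither branch tells us whether a Hawkes process with \emph{fixed, local} interactions can oscillate forever.

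The same question has a long history for interacting particle systems. Physical arguments predict that short-range noisy systems in continuous time can oscillate only in dimension $d\geq3$ (\cite{GMSB}). For finite-range systems in $d=1$, oscillations were ruled out in \cite{Mou,RV}. The known examples with $d\geq3$ are diffusions on the circle with a constant drift added to every spin (\cite{MS}), and finite-state systems whose rates have infinite range (\cite{JK}). Long-range examples in $d\leq2$ are given in \cite{KJ}. To our knowledge, no example on $\Z^d$ with finitely many states and finite range was known in any dimension; see \cite{Sw} for a discussion of this problem.

In this paper, we show that sustained oscillations occur in both settings. Our Hawkes process lives on $\R^d$ and has conditional intensity density
\begin{equation}\label{intensity}
\lambda_t(x)=\nu\exp\Bigg(-\sum_{\substack{(s,y)\in N\\ t-1<s<t}}W(x-y)\,g(t-s)\Bigg).
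\end{equation}
Here $\nu>0$ is a constant drive, $W\geq0$ has bounded support, and $g$ is a symmetric bump such as $\sin^2(\pi t)$. There is a single type of event, and the intensity is positive and bounded. The exponential link is a standard choice; see \cite{BJKN} for its theory in the univariate case.

The model is defined in Section~\ref{sec:def}. In Section~\ref{sec:rev} we solve it exactly on bounded spaces. Proposition~\ref{prop:gibbs} shows that the stationary process is reversible, and that its events in one unit of time, with times read modulo $1$, form a Gibbs point process. A shift of time rotates all these phases. For binary networks in discrete time, a related symmetry of the delays was used by Herz, Li and van Hemmen \cite{HLH} to obtain an equilibrium description.

Section~\ref{sec:high} treats $d\geq3$ and large $\nu$. Theorem~\ref{thm:torus} shows that the stationary process on a torus of side $L$ has a macroscopic rhythm, which keeps its phase for a time at least of order $L^d$. Theorem~\ref{thm:periodic} gives a version of the process on $\R^d$ whose mean rate is periodic and not constant. We use Ginibre's inequality \cite{Gin} and the unpredictable paths of \cite{BPP}. Such paths were applied to synchronization and to continuous symmetry breaking in \cite{AMMSS,GS}, and the plane rotator model on a percolation cluster was treated in \cite{DG}.

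Section~\ref{sec:low} shows that the condition $d\geq3$ is sharp. By Theorem~\ref{thm:low}, oscillations die out in $d\leq2$, for every $\nu$ and every initial history. We adapt the entropy method of Holley and Stroock \cite{HS} and combine it with a Mermin--Wagner argument in the form of \cite{FP}.

The period in these results equals the length of the memory. In Section~\ref{sec:finite} we show that no deterministic delay or continuous state is needed for a local system to oscillate. Theorem~\ref{thm:ips} gives a finite-state, finite-range particle system with strictly positive rates and a time-periodic law, for every $d\geq3$. Its proof can be read independently of Sections~\ref{sec:def}--\ref{sec:low}.

\subsection*{Conventions}
Point configurations are identified with sets. The time shift is $S_tN:=\{(s-t,x):(s,x)\in N\}$. A measurable function of a configuration is \emph{local} if it depends only on the configuration in a bounded set. For $\theta\in\R/\Z$, we write $|\theta|$ for the distance to $0$. Constants $C$ may change from line to line.

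\subsection*{Appendix}
Two auxiliary lemmas are proved in Appendices A and B.

\section{Definition of the model}\label{sec:def}

The space $\X$ is $\R^d$, a cube in $\R^d$, or the torus $\mathbb T_L:=(\R/L\Z)^d$ with $L\geq3$. In the last two cases we call $\X$ \emph{bounded}.

\begin{assumption}\label{ass}
The function $W:\R^d\to[0,\infty)$ is measurable, even and bounded. It vanishes outside the unit ball, and $W\geq w_0>0$ in a neighborhood of the origin. Moreover,
\[
g(t)=\sum_{k\geq1}a_k(1-\cos2\pi kt),\qquad a_k\geq0,\quad a_1>0,\quad\sum_{k\geq1}k^2a_k<\infty .
\]
\end{assumption}

Assumption~\ref{ass} is in force in Sections~\ref{sec:def}--\ref{sec:low}. It implies that $g$ is nonnegative, even, $1$-periodic and $C^2$, and that $g(\theta)\leq C|\theta|^2$. In particular, $g(1-t)=g(t)$.

\begin{definition}
Let $t_0\in[-\infty,\infty)$. A locally finite point process $N$ on $\R\times\X$ is a \emph{solution on $(t_0,\infty)$} if it has no simultaneous events after $t_0$ and
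\begin{equation}\label{comp}
\E\sum_{(t,x)\in N}\varphi(t,x)=\E\iint\varphi(t,x)\lambda_t(x)\dd x\dd t
\end{equation}
for all nonnegative $\varphi$ that vanish for $t\leq t_0$ and are predictable for the natural filtration. Here $\lambda$ is given by \eqref{intensity}. If $t_0=-\infty$, the solution is \emph{entire}.
\end{definition}

\begin{remark}
This is the unmarked nonlinear graphon Hawkes process of \cite{BLM}, Definition~2, with graphon $W(x-y)$, kernel $h=g\mathbf 1_{(0,1)}$, link $f(u)=\nu e^{-u}$ and $\lambda_\infty=0$. The spectral condition of \cite{BLM} reads $\nu\|W\|_{L^1}\|h\|_{L^1}<1$. We are interested in large $\nu$.
\end{remark}

The next lemma collects standard facts; see Appendix A for the proof. Let $\mathrm{Poi}$ denote the law of the Poisson process of intensity $\nu\dd t\dd x$. We say that $N^j\to N$ \emph{locally} if $\E F(N^j)\to\E F(N)$ for all local $F\in L^1(\mathrm{Poi})$. Processes on a torus are extended periodically to $\R^d$.

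\begin{lemma}\label{lem:basic}
\begin{enumerate}[label=(\roman*)]
\item For finite $t_0$, every locally finite history extends to a solution on $(t_0,\infty)$. Its law after $t_0-1$ is determined by the law of its events in $(t_0-1,t_0]$. After $t_0$, it can be realized as a subset of a process with law $\mathrm{Poi}$.
\item On a bounded box $B\subset(t_0,\infty)\times\X$, the law of a solution has a density with respect to $\mathrm{Poi}$ that is at most $e^{\nu|B|}$.
\item Let $N^j$ be solutions on $(t_j,\infty)$ with $t_j\to-\infty$, either on $\R^d$ or on tori whose sides tend to infinity. Then a subsequence converges locally to an entire solution on $\R^d$.
\item If $\X$ is bounded, all entire solutions have the same law.
\end{enumerate}
\end{lemma}

\section{Stationarity and reversibility on bounded spaces}\label{sec:rev}

Let $\X$ be bounded. The \emph{energy} of a finite set $\eta\subset\R\times\X$ is
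\[
U(\eta):=\sum_{\{(s,x),(t,y)\}\subset\eta}W(x-y)\,g(t-s)\,\mathbf 1\{|t-s|<1\},
\]
where the sum is over unordered pairs of distinct points. Let $\pi_\X$ be the probability measure with density $\mathcal Z^{-1}e^{-U}$ with respect to $\mathrm{Poi}$ on $I\times\X$, where $I$ is an interval of length $1$. On such an interval the indicator plays no role. We may therefore read times as \emph{phases} in $\R/\Z$, and $\pi_\X$ is invariant under a common rotation or reflection of all phases.

\begin{proposition}\label{prop:gibbs}
On a bounded space $\X$ there is a unique entire solution. It is stationary and invariant under time reversal, and its events in any unit time interval have law $\pi_\X$. Its intensity at $(t-1,x)$ in reversed time, given the events after $t-1$, equals $\lambda_t(x)$.
\end{proposition}

\begin{proof}
Let $a<b$. Draw the events in $(a-1,a]$ from $\pi_\X$ and run the process until time $b$. By the likelihood formula for point processes (\cite{Jac}), the resulting law on $(a-1,b]\times\X$ has density
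\begin{equation}\label{density}
\mathcal Z^{-1}\exp\Big(-U(N)-\int_a^b\int_\X(\lambda_t(x)-\nu)\dd x\dd t\Big)
\end{equation}
with respect to $\mathrm{Poi}$. Let $N^*$ be the image of $N$ under $s\mapsto a+b-1-s$. Then $U(N^*)=U(N)$, and $g(1-u)=g(u)$ gives
\begin{equation}\label{flip}
\lambda_{a+b-t}(x;N^*)=\lambda_t(x;N).
\end{equation}
Hence \eqref{density} is invariant under $N\mapsto N^*$. The events in $(b-1,b]$ are thus distributed as the reflection of those in $(a-1,a]$, so they have law $\pi_\X$. As $b$ is arbitrary, Lemma~\ref{lem:basic}(i) shows that the process is stationary, and so it extends to an entire solution. Uniqueness is Lemma~\ref{lem:basic}(iv). The last claim follows from \eqref{flip}, because time $a+b-t$ for $N^*$ is time $t-1$ for $N$.
\end{proof}

We measure the amplitude and phase of the rhythm by
\[
R_t:=\frac1{|\X|}\sum_{\substack{(s,x)\in N\\ t-1<s\leq t}}e^{2\pi\ii s}.
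\]
For a Poisson process, $\E|R_t|^2=\nu/|\X|$. A forward--backward martingale decomposition, as in \cite{LZ}, shows that $R_t$ moves slowly.

\begin{corollary}\label{cor:slow}
For the stationary solution on a bounded space, $\E|R_{s+t}-R_s|^2\leq4\nu t/|\X|$ for $s\in\R$ and $t\geq0$.
\end{corollary}

\begin{proof}
By stationarity we may take $s=0$. Then $|\X|(R_t-R_0)$ is the sum of $e^{2\pi\ii u}$ over the event times $u\in(0,t]$, minus the same sum over $u\in(-1,t-1]$. Subtract $\int_0^t\int_\X e^{2\pi\ii u}\lambda_u(x)\dd x\dd u$ from both sums. The first becomes a martingale increment. By Proposition~\ref{prop:gibbs}, the second becomes a martingale increment in reversed time. Each has second moment at most $\nu t|\X|$.
\end{proof}

\section{Sustained oscillations in dimension three and higher}\label{sec:high}

We first collect some technical results (Section~\ref{sec:tech}). We then treat large tori (Section~\ref{sec:tori}) and the whole space (Section~\ref{sec:whole}).

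\subsection{Technical results}\label{sec:tech}
We use two published results. The first is Ginibre's inequality \cite{Gin}.
\begin{itemize}
\item[(G)] Let $\langle\cdot\rangle$ be the expectation for the density proportional to $\exp(\sum_{m\in\Z^n}J_m\cos2\pi m\cdot\theta)$ on $(\R/\Z)^n$, where the $J_m\geq0$ are summable. Then each $\langle\cos2\pi m\cdot\theta\rangle$ is nonnegative and nondecreasing in all the couplings.
\end{itemize}
The second is due to Benjamini, Pemantle and Peres \cite{BPP}.
\begin{itemize}
\item[(U)] There are $\alpha>1/2$, $C<\infty$ and a process $(V_n)_{n\geq0}$ on $\Z$ with $V_0=0$ and steps $\pm1$, such that $\P(V_{n+k}=x\mid V_0,\dots,V_n)\leq Ck^{-\alpha}$ for all $n\geq0$, $k\geq1$ and $x\in\Z$.
\end{itemize}
Let $\Gamma$ be the process on $\Z^2$ whose coordinates are independent copies of $V$. Let $\Gamma'$ be an independent copy of $\Gamma$, and put $Q:=\#\{n\geq0:\Gamma_n=\Gamma'_n\}$. Conditioning on $\Gamma'$ and using (U) repeatedly gives $\E\binom{Q-1}{m}\leq(C^2\sum_kk^{-2\alpha})^m$. Therefore
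\begin{equation}\label{EIT}
\E z^Q\to1\qquad\text{as }z\downarrow1 .
\end{equation}

Under $\pi_{\mathbb T_L}$, let $X$ be the set of spatial locations. With respect to the Poisson process of intensity $\nu$ on $\mathbb T_L$, it has a density proportional to
\[
Z(X):=\int\exp\Big(-\sum_{\{x,y\}\subset X}W(x-y)g(\theta_x-\theta_y)\Big)\prod_{x\in X}\dd\theta_x .
\]
Given $X$, the law of the phases $(\theta_x)_{x\in X}$ is of the form in (G).

Fix $b\in(0,1]$ such that $W(x)\geq w_0$ whenever $\|x\|_\infty\leq2b$, and put $J:=w_0a_1$. Divide $\mathbb T_L$ into $q^d$ equal cubes, where $q:=\lceil L/b\rceil$. Their side lies in $[b/2,b]$. If $x,y\in X$ lie in equal or touching cubes, the coupling of $\cos2\pi(\theta_x-\theta_y)$ is at least $J$. Call a cube \emph{$k$-good} if it contains at least $k$ points of $X$. The following lemma is proved in Appendix B. Comparisons of this kind were used for continuum Potts models in \cite{GH}.

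\begin{lemma}\label{lem:good}
For all $k\geq1$ and $p<1$ there is $\nu_0$ such that, for $\nu\geq\nu_0$ and $L\geq3$, the set of $k$-good cubes under $\pi_{\mathbb T_L}$ stochastically dominates Bernoulli site percolation with parameter $p$.
\end{lemma}

The next lemma bounds correlations in terms of overlaps of paths. Bounds of this type are obtained in \cite{AMMSS,GS} from a Bayesian reconstruction argument. We give a direct proof.

\begin{lemma}\label{lem:paths}
There is $C_J\in[1,\infty)$, depending only on $J$, with the following property. On a finite directed graph, let $\langle\cdot\rangle$ be the expectation for the density proportional to $\prod_{(x,y)}\exp(J\cos2\pi(\theta_x-\theta_y))$, where the product is over the edges. Let $\gamma,\gamma'$ be independent copies of a random self-avoiding directed path from $u$ to $v$, and let $|\gamma\cap\gamma'|$ be their number of common edges. Then
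\[
\langle\cos2\pi(\theta_u-\theta_v)\rangle^2\;\E\big[C_J^{|\gamma\cap\gamma'|}\big]\geq1 .
\]
\end{lemma}

\begin{proof}
Write $e^{J\cos2\pi\theta}=\sum_{n\in\Z}I_ne^{2\pi\ii n\theta}$. Expanding the exponential shows that $I_n=I_{-n}$ and that $I_n\,|n|!\,(J/2)^{-|n|}\in[1,e^{J^2/4}]$. So there is $C_J\geq1$ with $I_{n-1}^2\leq C_JI_nI_{n-2}$ for all $n\in\Z$.

For an integer-valued function $j$ on the edges, put $w(j):=\prod_eI_{j_e}$. Let $\mathcal J_i$ be the set of those $j$ with divergence $i(\delta_u-\delta_v)$, and let $\mathsf Z_i:=\sum_{j\in\mathcal J_i}w(j)$. Then $\mathsf Z_1=\mathsf Z_{-1}$, and integrating out the phases shows that the correlation equals $\mathsf Z_1/\mathsf Z_0$.

We view a path as an element of $\mathcal J_1$. Subtracting it maps $\mathcal J_i$ bijectively onto $\mathcal J_{i-1}$. In particular, $\mathsf Z_0=\sum_{j\in\mathcal J_1}\E\,w(j-\gamma)$. Comparing the factors edge by edge gives
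\[
\frac{w(j-\gamma)\,w(j-\gamma')}{w(j)}\leq C_J^{|\gamma\cap\gamma'|}\,w(j-\gamma-\gamma').
\]
By the Cauchy--Schwarz inequality,
\[
\mathsf Z_0^2\leq\mathsf Z_1\sum_{j\in\mathcal J_1}\frac{\E[w(j-\gamma)w(j-\gamma')]}{w(j)}\leq\mathsf Z_1\mathsf Z_{-1}\,\E\big[C_J^{|\gamma\cap\gamma'|}\big].\qedhere
\]
\end{proof}

\subsection{Large tori}\label{sec:tori}

\begin{theorem}\label{thm:torus}
Let $d\geq3$. There is $\nu_0<\infty$ such that, for all $\nu\geq\nu_0$, $L\geq6$ and $t\geq0$, the stationary solution on $\mathbb T_L$ satisfies
\[
\operatorname{Re}\E\big[R_t\overline{R_0}\big]\geq\frac12-\frac{2\nu t}{L^d}.
\]
\end{theorem}

\begin{proof}
By Corollary~\ref{cor:slow} and stationarity, it suffices to prove $\E|R_0|^2\geq1/2$. We first compare the phases in two cubes on a coordinate axis, and then in two arbitrary cubes.

Put $\epsilon:=1/(16d^2)$. By \eqref{EIT}, we can choose $k$ and $p\in(3/4,1)$ with
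\begin{equation}\label{choice}
\E\Big[\big(p^{-1}(1+C_J^2/k)\big)^{2Q}\Big]\leq\frac1{1-\epsilon}.
\end{equation}
Take $\nu_0$ from Lemma~\ref{lem:good}. In each $k$-good cube, select $k$ points of $X$ by a fixed rule and label them $1,\dots,k$. If the cube $B$ is good and $x$ is its point with label $1$, set $\zeta_B:=e^{2\pi\ii\theta_x}$. Otherwise set $\zeta_B:=0$.

Index the cubes by $(\Z/q\Z)^d$, and let $B'=B+re_1$ with $2\leq r\leq q/2$. For $0\leq n\leq r$, slice $n$ consists of the cubes with the same first coordinate as $B+ne_1$. Given a set $\omega$ of cubes, form a graph with $k$ labeled vertices in each cube of $\omega$. Draw an edge from each vertex in slice $n<r$ to each vertex in a touching cube of slice $n+1$. Let $G(\omega)$ be the correlation of Lemma~\ref{lem:paths} between the vertices with label $1$ in $B$ and $B'$, with $G(\omega):=0$ unless $B,B'\in\omega$. By (G), the function $G$ is increasing, and $\operatorname{Re}\E[\zeta_B\overline{\zeta_{B'}}\mid X]$ is at least the value of $G$ at the set of good cubes. Lemma~\ref{lem:good} then gives
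\[
\operatorname{Re}\E[\zeta_B\overline{\zeta_{B'}}]\geq\E_pG,
\]
where $\E_p$ refers to Bernoulli percolation $\omega$.

Let $\gamma$ be the random path that visits the cubes
\[
B+(n,\Gamma_{\min(n,r-n)},0,\dots,0),\qquad n=0,\dots,r .
\]
It uses label $1$ in $B$ and $B'$, and independent uniform labels in the other cubes. This is where $d\geq3$ is needed. Call $\gamma$ \emph{open} if all its cubes are in $\omega$, and let $\gamma'$ be an independent copy. For fixed $\omega$, put
\[
Y_1:=p^{-(r+1)}\P(\gamma\text{ open}),\qquad Y_2:=p^{-2(r+1)}\E\big[C_J^{|\gamma\cap\gamma'|};\ \gamma,\gamma'\text{ open}\big].
\]
Lemma~\ref{lem:paths}, applied to $\gamma$ conditioned to be open, gives $Y_1\leq G\sqrt{Y_2}$. Since $0\leq G\leq1$,
\[
1=(\E_pY_1)^2\leq\E_p[G]\;\E_p[Y_2].
\]
If $Q'$ is the number of cubes visited by both paths, then $\E_pY_2=\E[p^{-Q'}C_J^{|\gamma\cap\gamma'|}]$. The transverse displacements are at most $q/4$, so $Q'\leq2Q$. Because $r\geq2$, the number of common edges is at most twice the number of common interior vertices. Given the cubes of both paths, each common interior cube contains a common vertex with probability $1/k$, independently. Thus $\E_pY_2$ is at most the left-hand side of \eqref{choice}. We conclude that $\operatorname{Re}\E[\zeta_B\overline{\zeta_{B'}}]\geq1-\epsilon$, and hence $\E|\zeta_B-\zeta_{B'}|^2\leq2\epsilon$.

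The same bound holds along the other axes. Since $q\geq6$, any two cubes are joined by at most $2d$ moves along axes, each of length between $2$ and $q/2$. So $\E|\zeta_B-\zeta_{B'}|^2\leq8d^2\epsilon$ for all $B,B'$. As $\E|\zeta_B|^2\geq p$, it follows that
\[
\operatorname{Re}\E[\zeta_B\overline{\zeta_{B'}}]\geq p-4d^2\epsilon\geq\tfrac12 .
\]
Finally, $L^{2d}|R_0|^2=\sum_{x,y\in X}\cos2\pi(\theta_x-\theta_y)$. By (G), every term has nonnegative conditional expectation given $X$. Keeping only the points with label $1$ gives $\E|R_0|^2\geq\frac12(q/L)^{2d}\geq\frac12$.
\end{proof}

\subsection{The whole space}\label{sec:whole}

\begin{theorem}\label{thm:periodic}
Let $d\geq3$ and $\nu\geq\nu_0$. There is an entire solution on $\R^d$ whose law is invariant under all spatial translations and under $S_1$, and whose mean rate $r(t):=\E\lambda_t(x)$ satisfies
\[
\int_0^1r(t)\cos(2\pi t)\dd t>0 .
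\]
In particular, $r$ has minimal period $1$ and the solution is not stationary.
\end{theorem}

\begin{proof}
Let $\P_L$ be the stationary law on $\mathbb T_L$. We bias it towards one value of the phase in the distant past. The map $\phi(z):=z/\max(1,|z|)$ is $1$-Lipschitz on $\mathbb C$. For $n\in\Z$ put $\varrho_n:=1+\operatorname{Re}\phi(R_n)$. The law of $R_n$ is rotation invariant, so $\varrho_n$ is a probability density. Corollary~\ref{cor:slow} gives
\begin{equation}\label{rho}
\E_L|\varrho_n-\varrho_m|^2\leq4\nu|n-m|L^{-d}.
\end{equation}
For integer $L$, let $\tilde\P_L:=\varrho_{-L}\P_L$. The density depends only on the events up to time $-L$, so $N$ is a solution on $(-L,\infty)$ under $\tilde\P_L$. By Lemma~\ref{lem:basic}(iii), a subsequence converges locally to an entire solution. Each $\tilde\P_L$ is invariant under spatial translations. Its image under $S_1$ is $\varrho_{-L-1}\P_L$, so by \eqref{rho} the limit is also invariant under $S_1$.

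The variable $L^d|R_0|$ is dominated by a Poisson variable of mean $\nu L^d$, so $\E_L|R_0|^4$ is bounded in $L$. By \eqref{rho} and rotation invariance,
\[
\tilde\E_LR_0=\E_L[R_0\varrho_0]+o(1)=\tfrac12\E_L\big[|R_0|\min(|R_0|,1)\big]+o(1).
\]
By Theorem~\ref{thm:torus} and the Paley--Zygmund inequality, the last expectation is bounded away from $0$. On the other hand, by translation invariance, $\tilde\E_LR_0$ is the expected sum of $e^{2\pi\ii s}$ over the events in $(-1,0]\times[0,1]^d$. Along the subsequence this tends to $\int_0^1r(t)e^{2\pi\ii t}\dd t$.
\end{proof}

\section{Large-time behavior in dimensions one and two}\label{sec:low}

In this section, $d\leq2$, $\nu>0$ is arbitrary, and $N$ is any solution on $(0,\infty)$ with $\X=\R^d$. We do not assume spatial homogeneity.

\begin{theorem}\label{thm:low}
For every bounded local $F$ and every $s\in\R$,
\[
\lim_{T\to\infty}\frac1T\int_0^T\big|\E F(S_{t+s}N)-\E F(S_tN)\big|\dd t=0 .
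\]
\end{theorem}

For a solution that is periodic in law, the integrand is periodic. It is also continuous if $F$ is a Laplace functional with a continuous, compactly supported test function. Together with Theorem~\ref{thm:periodic}, this gives a dichotomy.

\begin{corollary}
Under Assumption~\ref{ass}, the process \eqref{intensity} on $\R^d$ has a time-periodic, nonstationary entire solution for some $\nu$ if and only if $d\geq3$.
\end{corollary}

The proof of Theorem~\ref{thm:low} has two parts. We first show that events eventually leave the memory at the same conditional rate at which they enter it. We then show that exact equality of these rates forces stationarity.

\subsection{Entropy dissipation}
Let $\Lambda_n:=[-n,n]^d$ and $\Delta_n:=\Lambda_n\setminus\Lambda_{n-1}$. Write $\eta_t:=N\cap((t-1,t)\times\R^d)$, and let $\eta^n_t$ be its restriction to $\Lambda_n$. Let $\lambda^n_t(x)$ be given by \eqref{intensity}, using only the events in $\eta_t^n$. Then $\lambda\leq\lambda^n\leq\nu$, and $\lambda^n=\lambda$ on $\Lambda_{n-1}$.

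For $t>1$ and $x\in\Lambda_n$, the \emph{entry rate} is $\alpha^n_t(x):=\E[\lambda_t(x)\mid\eta^n_t]$. The \emph{exit rate} $\beta^n_t(x)$ is the function of $(t,x,\eta^n_t)$ that satisfies
\begin{equation}\label{exit}
\E\sum_{\substack{(t-1,x)\in N\\t>1,\ x\in\Lambda_n}}\varphi(t,x,\eta^n_t)=\E\int_1^\infty\!\!\int_{\Lambda_n}\varphi(t,x,\eta^n_t)\beta^n_t(x)\dd x\dd t
\end{equation}
for all measurable $\varphi\geq0$. It exists by Lemma~\ref{lem:basic}(ii). Indeed, on a bounded box the time-reversed process is absolutely continuous with respect to $\mathrm{Poi}$ and so has an intensity, and we take its conditional expectation given $\eta^n_t$. By \eqref{exit},
\begin{equation}\label{tower}
\beta^n_t(x)=\E[\beta^{n+1}_t(x)\mid\eta^n_t]\qquad\text{for a.e.\ }t>1,\ x\in\Lambda_n .
\end{equation}

\begin{lemma}\label{lem:diss}
For every $n\geq2$, we have $\displaystyle\lim_{T\to\infty}\frac1T\int_1^T\!\!\int_{\Lambda_{n-1}}\E|\beta^n_t(x)-\lambda_t(x)|\dd x\dd t=0$.
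\end{lemma}

\begin{proof}
Put $D(a|b):=a\log(a/b)-a+b$. This function is jointly convex, and $D(a|b)\geq(\sqrt a-\sqrt b)^2$. Let $H_n(t)\geq0$ be the relative entropy of the law of $\eta^n_t$ with respect to $\pi_{\Lambda_n}$. We first prove that
\begin{equation}\label{balance}
H_n(T)-H_n(1)\leq\int_1^T\!\!\int_{\Lambda_n}\E\big[D(\alpha^n|\lambda^n)-D(\beta^n|\lambda^n)\big]\dd x\dd t .
\end{equation}

Let $1\leq a<b$. Consider the relative entropy of the law of $N$ on $(a-1,b]\times\Lambda_n$ with respect to the stationary solution on $\X=\Lambda_n$. It is finite by Lemma~\ref{lem:basic}(ii) and \eqref{density}. The relative entropy of two point process laws equals that of their initial conditions plus the expected integral of $D$ of their intensities (\cite{Jac,Leo}). We use this formula in both directions of time. By Proposition~\ref{prop:gibbs},
\[
H_n(a)+\int_a^b\!\!\int_{\Lambda_n}\E D(\tilde\alpha|\lambda^n)=H_n(b)+\int_a^b\!\!\int_{\Lambda_n}\E D(\tilde\beta|\lambda^n).
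\]
Here $\tilde\alpha_t(x)$ is the conditional expectation of $\lambda_t(x)$ given the events in $(a-1,t)\times\Lambda_n$, and $\tilde\beta_t(x)$ is the reversed-time intensity at $(t-1,x)$ given the events in $(t-1,b]\times\Lambda_n$.

By Jensen's inequality, $\E D(\tilde\beta|\lambda^n)\geq\E D(\beta^n|\lambda^n)$. If $(a-1,t-1]\times\Lambda_n$ contains no event, then $\tilde\alpha_t(x)$ agrees with a $[0,\nu]$-valued function of $\eta_t^n$. Hence $\E|\tilde\alpha-\alpha^n|\leq2\nu^2|\Lambda_n|(b-a)$. Also $0\leq\tilde\alpha\leq\lambda^n$, so $D(\tilde\alpha|\lambda^n)\leq\nu$. Summing over a partition of $[1,T]$ and letting its mesh tend to $0$ gives \eqref{balance}.

For $x\in\Lambda_{n-1}$ we have $\alpha^n=\lambda^n=\lambda$, so the integrand in \eqref{balance} is $-\delta_n(t,x)$, where
\[
\delta_n(t,x):=\E D(\beta^n_t(x)|\lambda_t(x)).
\]
By \eqref{tower} and Jensen's inequality, $\delta_n\leq\delta_{n+1}$ on $\Lambda_{n-1}$.

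For $x\in\Delta_n$, the integrand is at most $\nu$. We claim that it is also at most $C\sqrt{\delta_{n+1}(t,x)}$, with $C$ independent of $n,t,x$. The function $D(\cdot|\lambda^n)$ is convex with its minimum at $\lambda^n$, and $\alpha^n\leq\lambda^n\leq\nu$. So
\[
D(\alpha^n|\lambda^n)-D(\beta^n|\lambda^n)\leq\min(|\beta^n-\alpha^n|,\nu)\,\log(\lambda^n/\alpha^n).
\]
By Jensen's inequality, the logarithm is at most $\E[\log(\nu/\lambda)\mid\eta^n_t]$. This is bounded in $L^2$ by Lemma~\ref{lem:basic}(i). Treating the cases $\beta^n\leq4\nu$ and $\beta^n>4\nu$ separately gives $\min(|\beta^n-\alpha^n|,\nu)^2\leq9\nu D(\beta^n|\alpha^n)$. By \eqref{tower} and joint convexity, $\E D(\beta^n|\alpha^n)\leq\delta_{n+1}$. The claim now follows from the Cauchy--Schwarz inequality. We have shown that
\begin{equation}\label{flux}
\int_1^T\!\!\int_{\Lambda_{n-1}}\delta_n\leq H_n(1)+\int_1^T\!\!\int_{\Delta_n}\min\big(\nu,C\sqrt{\delta_{n+1}}\big).
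\end{equation}

By \eqref{flux}, any sequence $T\to\infty$ has a subsequence along which all the limits
\[
e_n:=\lim\frac1T\int_1^T\!\!\int_{\Lambda_{n-1}}\delta_n,\qquad u_n:=\lim\frac1T\int_1^T\!\!\int_{\Delta_n}\delta_{n+1}
\]
exist and are finite. Put $s_n:=u_1+\dots+u_n$. Since $d\leq2$, we have $|\Delta_n|\leq Cn$. Monotonicity of $\delta_n$ and \eqref{flux} give
\[
s_{n-1}\leq e_n\leq\min\big(Cn,\sqrt{Cnu_n}\big).
\]
Suppose that $s_{n-1}>0$ for some $n$, and hence for all larger $n$. Then $s_n\geq s_{n-1}+s_{n-1}^2/(Cn)$, so
\[
\frac1{s_{n-1}}-\frac1{s_n}\geq\frac1{Cn+s_{n-1}}\geq\frac1{2Cn}.
\]
The left-hand side is summable and the right-hand side is not. So all $u_n$ vanish, and therefore all $e_n$ vanish. The lemma follows because $|a-b|\leq D(a|b)+2\sqrt{\nu D(a|b)}$ when $b\leq\nu$.
\end{proof}

\subsection{Stationarity of limit points}
A \emph{test function} is a bounded measurable $\varphi(t,x,\eta)$ that vanishes for $(t,x)$ outside a bounded set and is local in $\eta$, with a fixed region of dependence.

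\begin{lemma}\label{lem:mw}
Let $N$ be an entire solution on $\R^d$, $d\leq2$, such that
\begin{equation}\label{equal}
\E\sum_{(t-1,x)\in N}\varphi(t,x,\eta_t)=\E\iint\varphi(t,x,\eta_t)\lambda_t(x)\dd x\dd t
\end{equation}
for all test functions $\varphi$. Then $N$ is stationary.
\end{lemma}

\begin{proof}
Let $\xi_t\subset(\R/\Z)\times\R^d$ consist of the events in $(t-1,t]$, with times read modulo $1$. We read $\eta_t$ in the same way. Let $\Phi$ be bounded and local, and set $\varphi(t,x,\eta):=\Phi(\eta\cup\{(t,x)\})-\Phi(\eta)$. Then $\Phi(\xi_t)$ increases by $\varphi(t,x,\eta_t)$ when $(t,x)\in N$, and decreases by the same amount when $(t-1,x)\in N$. By Lemma~\ref{lem:basic}(ii), no two such changes are simultaneous. So \eqref{comp} and \eqref{equal} show that $\E\Phi(\xi_t)$ is constant. Thus the law $\pi$ of $\xi_t$ does not depend on $t$.

Next we show that $\pi$ is a Gibbs measure. Apply \eqref{comp} to $\varphi(t,x,\eta_t)\mathbf 1\{0<t\leq1\}$, for a test function $\varphi$ of the phases and locations. On the left-hand side, replace $\eta_t$ by $\xi_{\lceil mt\rceil/m}\setminus\{(t,x)\}$. By dominated convergence, the error vanishes as $m\to\infty$. Each $\xi_{j/m}$ has law $\pi$, so we obtain
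\[
\E_\pi\sum_{(\theta,x)\in\xi}\varphi\big(\theta,x,\xi\setminus\{(\theta,x)\}\big)=\nu\,\E_\pi\iint\varphi(\theta,x,\xi)\,e^{-\sum_{(\theta',y)\in\xi}W(x-y)g(\theta-\theta')}\dd x\dd\theta .
\]
This identity is equivalent to the DLR equations for the pair potential $W(x-y)g(\theta-\theta')$; see \cite{NZ}. In particular, given all locations and the phases outside a bounded set, the phases inside have a density proportional to $e^{-U}$, where $U$ includes the pairs with at least one point inside.

Fix $s\in\R$ and a bounded local $\Phi$. Let $\chi$ be smooth and compactly supported on $\R^d$, with $\chi=s$ on the region on which $\Phi$ depends. Let $\xi^\pm$ be obtained from $\xi$ by adding $\pm\chi(x)$ to the phase of each point at $x$, and let $\pi^\pm$ be its law. By the conditional densities just described, the relative entropies satisfy
\begin{align*}
H(\pi|\pi^+)+H(\pi|\pi^-)&=\E_\pi\big[U(\xi^+)+U(\xi^-)-2U(\xi)\big]\\
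&\leq\|g''\|_\infty\,\nu^2\iint W(x-y)(\chi(x)-\chi(y))^2\dd x\dd y\leq C\int|\nabla\chi|^2 ,
\end{align*}
where we used that $\xi$ is a subset of a Poisson process. For $d\leq2$, the last integral can be made arbitrarily small. Pinsker's inequality then shows that $\E_\pi\Phi$ is unchanged when all phases are rotated by $s$. So $\pi$ is rotation invariant.

The events of $S_tN$ in $(-1,0]$ are given by $\xi_t$ rotated by $-t$. Their law therefore does not depend on $t$, and Lemma~\ref{lem:basic}(i) shows that $N$ is stationary.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Suppose that the claim fails. Then, for some $\epsilon>0$, the integrand exceeds $\epsilon$ on a set of times of positive upper density. By Lemma~\ref{lem:diss}, we can choose $t_j>j+1$ in this set such that
\[
\int_{t_j-j}^{t_j+j}\int_{\Lambda_{n-1}}\E|\beta^n_t(x)-\lambda_t(x)|\dd x\dd t\leq\frac1j\qquad\text{for }2\leq n\leq j .
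\]
By Lemma~\ref{lem:basic}(iii), a subsequence of $S_{t_j}N$ converges locally to an entire solution $N'$. By \eqref{exit}, $N'$ satisfies \eqref{equal}, so it is stationary by Lemma~\ref{lem:mw}. This contradicts $|\E F(S_sN')-\E F(N')|\geq\epsilon$.
\end{proof}

\section{Sustained oscillations with finitely many states}\label{sec:finite}

We now consider networks without any deterministic delay. Events occur at the sites of $\Z^d$ and have types in a finite set $\mathcal S$. The state $\sigma_x$ of site $x$ is the type of its latest event, and an event of type $s\neq\sigma_x$ occurs at $x$ with intensity $c_x(\sigma,s)$. This is an interacting particle system on $\mathcal S^{\Z^d}$ in the sense of \cite{Lig}. We denote its semigroup by $(P_t)_{t\geq0}$.

\begin{theorem}\label{thm:ips}
Let $d\geq3$. There are a finite set $\mathcal S$ and translation-invariant rates $c_x(\sigma,s)$ with the following properties.
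\begin{enumerate}[label=(\roman*)]
\item For all $\sigma$ and $s\neq\sigma_x$, the rate $c_x(\sigma,s)$ is strictly positive. It depends only on $s$ and on the $\sigma_y$ with $\|y-x\|_\infty\leq1$.
\item There are translation-invariant probability measures $(\mu_t)_{t\in\R}$ with $\mu_{t+2\pi}=\mu_t$ and $\mu_sP_t=\mu_{s+t}$ for $t\geq0$.
\item For some local function $m$ and some $c>0$, we have $\mu_t(m)=c\cos t$ for all $t$.
\end{enumerate}
\end{theorem}

As in Jahnel and K\"ulske \cite{JK}, the dynamics combines a rotation of Gibbs measures with a Glauber dynamics that preserves them. In \cite{JK} the finite state space comes from dividing the circle into arcs, which makes the range infinite. We instead truncate the algebra of observables of the plane rotator model. This gives a finite-state, finite-range Gibbs measure on which rotations act through a single-site matrix. The matrix need not have nonnegative off-diagonal entries, but adding a fast Glauber dynamics makes all rates positive.

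\subsection{A truncated plane rotator model}
Let $\Lambda:=(\Z/L\Z)^d$ with $L\geq4$ even. Its edges are the pairs $e=(x,x+e_i)$. For $p$ in the dual torus, put $\varepsilon(p):=2\sum_i(1-\cos p_i)$. Since $d\geq3$, we can fix $\beta>0$ such that
\begin{equation}\label{beta}
\frac1{|\Lambda|}\sum_{p\neq0}\frac1{\beta\varepsilon(p)}\leq\frac18\qquad\text{for all }L .
\end{equation}

For $n\geq2$, let $\mathcal A$ be the algebra of real polynomials in $z=(u,v)$, modulo the monomials of degree larger than $n$. It is finite-dimensional, so exponentials are defined in it. For $P\in\mathcal A$, let $\ell(P)$ be the average over the unit circle of the representative of degree at most $n$. The group $O(2)$ acts on $\mathcal A$ by automorphisms that preserve $\ell$. In particular, the derivation $\mathcal D:=u\partial_v-v\partial_u$ satisfies $\ell\circ\mathcal D=0$.

Elements of tensor powers of $\mathcal A$ are written as polynomials in several variables $z_x=(u_x,v_x)$. There, $\ell$ is applied in every variable, and $\mathcal D$ is summed over the variables. The edge weight
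\[
\kappa(z,z'):=\exp\big(\beta(8+z\cdot z')\big)\in\mathcal A\otimes\mathcal A
\]
is $O(2)$-invariant, so $\mathcal D\kappa=0$. The functional $\ell$ is not positive on squares. The next lemma nevertheless produces a probability measure.

\begin{lemma}\label{lem:positive}
For $n$ large enough, there are a finite set $\Sigma$, numbers $\gamma_\sigma>0$ and elements $a_\sigma,b_\sigma\in\mathcal A$, indexed by $\sigma\in\Sigma$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The elements $k_\sigma:=\gamma_\sigma a_\sigma\otimes b_\sigma$ span $\mathcal A\otimes\mathcal A$, and $\sum_\sigma k_\sigma=\kappa$.
\item Every product $P$ of $2d$ factors from $\{a_\sigma,b_\sigma:\sigma\in\Sigma\}$ satisfies
\[
\ell(P)>0,\qquad|\ell(uP)|,\ |\ell(vP)|\leq2\ell(P),\qquad\ell\big((u^2+v^2)P\big)\geq\tfrac12\ell(P).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For a power series in any number of variables, let $\|\cdot\|$ be the sum of the absolute values of its coefficients, each multiplied by $2^{\text{degree}}$. This norm is submultiplicative, and $\|8+z\cdot z'\|=16$. Choose $j_0\geq1$, independently of $n$, with $4\sum_{j>j_0}(16\beta)^j/j!<1$. Split the exponential series as
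\[
\kappa=1+\sum_{j=1}^{j_0}\frac{\beta^j}{j!}(8+z\cdot z')^j+\tau .
\]
We have $8+z\cdot z'=\frac12\sum_aa(z)a(z')$, where $a$ ranges over the four polynomials $2\pm u$ and $2\pm v$. So the middle sum is a finite positive combination of terms $a\otimes a$, with $a$ a product of at most $j_0$ of these polynomials.

For a multi-index $i$, put $f_i:=z^i/2^{|i|+1}$. In $\mathcal A\otimes\mathcal A$, we have a finite expansion $\tau=\sum_{|i|,|i'|\leq n}\tau_{ii'}f_i\otimes f_{i'}$, and $\sum|\tau_{ii'}|\leq4\|\tau\|<1$. Choose $c_{ii'}>|\tau_{ii'}|$ with $\sum c_{ii'}=1$. Then
\[
1+\tau=\sum_{|i|,|i'|\leq n}\ \sum_{s,s'=\pm1}\frac{c_{ii'}+ss'\tau_{ii'}}4\,(1+sf_i)\otimes(1+s'f_{i'}).
\]
The coefficients are positive, and these tensors span $\mathcal A\otimes\mathcal A$. This proves (i).

As polynomials, all factors used above have norm at most $4^{j_0}$ and are at least $1/2$ on the unit circle. Let $\ell_\infty$ be the average over the circle without truncation. For a product $P$ of $2d$ factors, we have $\ell_\infty(P)\geq4^{-d}$. Moreover, $|\ell_\infty(uP)|,|\ell_\infty(vP)|\leq\ell_\infty(P)$ and $\ell_\infty((u^2+v^2)P)=\ell_\infty(P)$. Every polynomial $P'$ satisfies $|\ell(P')-\ell_\infty(P')|\leq2^{-n}\|P'\|$. Since $\|P\|\leq4^{2dj_0}$ for all $n$, (ii) holds when $n$ is large.
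\end{proof}

Fix such an $n$. For a function $f$ of the edge labels $\sigma=(\sigma_e)$, with $\sigma_e\in\Sigma$, define
\[
[f]:=\sum_\sigma f(\sigma)\prod_{e=(x,y)}k_{\sigma_e}(z_x,z_y)\in\mathcal A^{\otimes\Lambda},\qquad\text{so that}\qquad[1]=\prod_{(x,y)}\kappa(z_x,z_y).
\]
Let $P_x(\sigma)$ be the product of the $a_{\sigma_e}$ over the edges leaving $x$ and the $b_{\sigma_e}$ over the edges entering $x$. Then
\begin{equation}\label{weights}
\ell([f])=\sum_\sigma f(\sigma)\prod_e\gamma_{\sigma_e}\prod_x\ell(P_x(\sigma)).
\end{equation}
By Lemma~\ref{lem:positive}, all weights in this sum are positive. So $\mu^L(f):=\ell([f])/\ell([1])$ is a probability measure, and it is a Gibbs measure for a finite-range interaction.

For $F\in\mathcal A^{\otimes\Lambda}$, write $\langle F\rangle:=\ell(F[1])/\ell([1])$. This functional is $O(2)$-invariant. Define the local functions
\[
m_x:=\frac{\ell(uP_x)}{\ell(P_x)},\qquad m'_x:=\frac{\ell(vP_x)}{\ell(P_x)},
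\]
which take values in $[-2,2]$. Expanding as in \eqref{weights} and using the $O(2)$-invariance, we obtain for $x\neq y$
\begin{equation}\label{dictionary}
\mu^L(m_x)=\mu^L(m'_x)=0,\qquad\mu^L(m_xm'_y)=\langle u_xv_y\rangle=0,\qquad\mu^L(m_xm_y)=\langle u_xu_y\rangle .
\end{equation}
In the same way, $\langle u_x^2\rangle=\frac12\langle u_x^2+v_x^2\rangle$ is at least $1/4$ and is bounded uniformly in $L$.

We now prove long-range order with the infrared bound of Fr\"ohlich, Simon and Spencer \cite{FSS}. That method does not need a positive single-site measure, as was used for truncated models in \cite{SS,Tag}. We include the argument.

\begin{lemma}\label{lem:lro}
For all even $L\geq4$, we have $|\Lambda|^{-1}\sum_x\langle u_0u_x\rangle\geq1/8$.
\end{lemma}

\begin{proof}
For $\phi\in\R^\Lambda$ and $e=(x,y)$, write $\nabla_e\phi:=\phi_y-\phi_x$ and $w_x:=z_x+(\phi_x,0)$. Define
\begin{align*}
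\mathsf Z(\phi)&:=\ell\Big([1]\prod_ee^{-\beta\nabla_eu\,\nabla_e\phi-\beta(\nabla_e\phi)^2/2}\Big)\\
&\phantom{:}=e^{8\beta d|\Lambda|}\,\ell\Big(\prod_xe^{d\beta|z_x|^2}\prod_{(x,y)}e^{-\beta|w_x-w_y|^2/2}\Big).
\end{align*}
The $u_x$ are nilpotent. Hence $\mathsf Z(\phi)$ is a polynomial in $\nabla\phi$ times $\exp(-\frac\beta2\sum_e(\nabla_e\phi)^2)$. As $\mathsf Z(0)>0$, the function $\mathsf Z$ attains a positive maximum.

Split $\Lambda$ into two mirror-image halves by a pair of planes that bisect edges. For each crossing edge, write
\[
e^{-\beta|w_x-w_y|^2/2}=e^{-\beta|w_x|^2/2}\,e^{-\beta|w_y|^2/2}\sum_i\frac{\beta^{|i|}}{i!}\,w_x^iw_y^i .
\]
The functional $\ell$ factorizes over the two halves. This gives an absolutely convergent expansion $\mathsf Z(\phi)=\sum_jc_jF_j(\phi')F_j(\phi'')$, with $c_j\geq0$ and real $F_j$. Here $\phi'$ is the restriction of $\phi$ to one half, and $\phi''$ is the mirror image of its restriction to the other. Let $\phi^+$ and $\phi^-$ be the mirror-symmetric extensions of $\phi'$ and $\phi''$. Then $\mathsf Z(\phi^\pm)\geq0$, and the Cauchy--Schwarz inequality gives
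\[
\mathsf Z(\phi)^2\leq\mathsf Z(\phi^+)\mathsf Z(\phi^-).
\]

Take a maximizer $\phi$ with the smallest number of edges for which $\nabla_e\phi\neq0$. If there is such an edge, cut through it. Then both $\phi^\pm$ are maximizers, and one of them has fewer such edges. So $\phi$ is constant, and $\mathsf Z\leq\mathsf Z(0)$ everywhere.

Expanding to second order at $0$ gives
\[
\beta\Big\langle\Big(\sum_e\nabla_eu\,\nabla_e\phi\Big)^2\Big\rangle\leq\sum_e(\nabla_e\phi)^2 .
\]
The matrix $(\langle u_xu_y\rangle)$ is real, symmetric and translation invariant. Its eigenvalues are $\hat G(p):=\sum_x\langle u_0u_x\rangle\cos(p\cdot x)$. The choice $\phi_x=\cos(p\cdot x)$ gives $\hat G(p)\leq1/(\beta\varepsilon(p))$ for $p\neq0$. By \eqref{beta},
\[
\frac{\hat G(0)}{|\Lambda|}=\langle u_0^2\rangle-\frac1{|\Lambda|}\sum_{p\neq0}\hat G(p)\geq\frac14-\frac18 .\qedhere
\]
\end{proof}

\subsection{The dynamics}

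\begin{proof}[Proof of Theorem~\ref{thm:ips}]
We first define the rates. We then find periodic families of measures on tori that solve the forward equation up to a small error, and pass to the limit.

\emph{Rates.} The map $K:\R^\Sigma\to\mathcal A\otimes\mathcal A$, $Kf:=\sum_\sigma f(\sigma)k_\sigma$, is onto by Lemma~\ref{lem:positive}(i). Let $K^+$ be a linear right inverse, and define the $\Sigma\times\Sigma$ matrix $A:=K^+\mathcal DK$. Then
\[
KA=\mathcal DK,\qquad A1=K^+\mathcal D\kappa=0 .
\]
So $Af(\sigma)=\sum_{\sigma'}A(\sigma,\sigma')(f(\sigma')-f(\sigma))$ has the form of a jump generator, with rates that may be negative. Let $A_e$ act as $A$ on the label of the edge $e$. Since $\mathcal D$ is a derivation,
\begin{equation}\label{intertwine}
\mathcal D[f]=\Big[\sum_eA_ef\Big].
\end{equation}

Let $\mathcal S:=\Sigma^d$, and let $\sigma_x$ consist of the labels of the $d$ edges leaving $x$. Let $E_xf$ be the conditional expectation of $f$ under $\mu^L$ given $(\sigma_y)_{y\neq x}$. By \eqref{weights}, the conditional law of $\sigma_x$ is proportional to
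\[
\ell(P_x)\prod_{i=1}^d\gamma_{\sigma_{(x,x+e_i)}}\,\ell(P_{x+e_i}).
\]
This formula does not depend on $L$ and involves only sites $y$ with $\|y-x\|_\infty\leq1$, so it also defines $E_x$ on $\Z^d$. The conditional probabilities take finitely many values, all positive. Hence, for a large enough constant $C_0$, the operator
\[
\mathcal L:=\sum_eA_e+C_0\sum_x(E_x-\mathrm{Id})
\]
has strictly positive rates for all single-site changes. These rates satisfy (i).

\emph{Measures on the torus.} Put $M_t:=|\Lambda|^{-1}\sum_x(u_x\cos t+v_x\sin t)$, and define
\[
\mu^L_t(f):=\frac{\ell\big((1+M_t/4)[f]\big)}{\ell([1])}=\mu^L(\varrho_tf),\qquad\varrho_t:=1+\frac1{4|\Lambda|}\sum_x(m_x\cos t+m'_x\sin t).
\]
We have $\varrho_t>0$, and $\mu^L(\varrho_t)=1$ by \eqref{dictionary}. So $\mu^L_t$ is a translation-invariant probability measure. Note that $\partial_tM_t=-\mathcal DM_t$. Since $\ell\circ\mathcal D=0$, the product rule and \eqref{intertwine} give
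\[
\frac{\mathrm d}{\mathrm dt}\mu^L_t(f)=\frac{\ell\big((1+M_t/4)\,\mathcal D[f]\big)}{\ell([1])}=\mu^L_t\Big(\sum_eA_ef\Big).
\]
Next, $E_x$ is self-adjoint in $L^2(\mu^L)$, and changing $\sigma_x$ changes $\varrho_t$ by at most $C/|\Lambda|$. Therefore
\[
|\mu^L_t(E_xf-f)|=\big|\mu^L\big(f\,(E_x\varrho_t-\varrho_t)\big)\big|\leq C\|f\|_\infty/|\Lambda| .
\]
The left-hand side vanishes if $f$ does not depend on $\sigma_x$. Thus, for each local $f$, uniformly in $t$,
\begin{equation}\label{forward}
\frac{\mathrm d}{\mathrm dt}\mu^L_t(f)=\mu^L_t(\mathcal Lf)+O(1/|\Lambda|).
\end{equation}

\emph{The limit.} The measures $\mu^L_t$ are affine functions of $(\cos t,\sin t)$. Along a subsequence of $L$, they therefore converge on local functions for all $t$ at once. The limits $\mu_t$ are translation invariant and $2\pi$-periodic in $t$. By \eqref{forward},
\[
\mu_t(f)-\mu_s(f)=\int_s^t\mu_r(\mathcal Lf)\dd r
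\]
for local $f$. For bounded rates of finite range, the local functions form a core for the generator (\cite{Lig}, Section~I.3). So the identity holds on the whole domain of $\mathcal L$. For $f$ in this domain, $r\mapsto\mu_{s+r}(P_{t-r}f)$ then has derivative $0$ on $[0,t]$. Hence $\mu_sP_t=\mu_{s+t}$, which proves (ii).

Finally, \eqref{dictionary} gives
\[
\mu^L_t(m_0)=\frac{\cos t}{4|\Lambda|}\sum_x\langle u_0u_x\rangle+O(1/|\Lambda|).
\]
By Lemma~\ref{lem:lro}, $\mu_t(m_0)=c\cos t$ with $c\geq1/32$. This proves (iii).
\end{proof}

\section{Concluding remarks}

We have shown that a graphon Hawkes process with constant drive and finite-range inhibition can oscillate forever. Within the class of Assumption~\ref{ass}, this is possible exactly when $d\geq3$. In the same dimensions, we have constructed finite-state, finite-range particle systems with positive rates and time-periodic laws. The following questions are not settled here.
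\begin{itemize}
\item Both constructions rely on an exact Gibbs structure. For the Hawkes process, it comes from the exponential link and the identity $g(1-t)=g(t)$. We do not know whether the oscillations survive general small perturbations of the link, the kernel or the rates.
\item Theorem~\ref{thm:periodic} provides an initial law from which the oscillation persists. We expect the empty history to have the same property for large $\nu$, but we have no proof.
\item Theorem~\ref{thm:ips} is false for $d=1$ (\cite{Mou,RV}). For general finite-range systems, our methods do not decide the case $d=2$.
\end{itemize}

\section*{Appendix A: Relegated proof of Section~\ref{sec:def}}

\begin{proof}[Proof of Lemma~\ref{lem:basic}]
(i) Let $\Pi$ be a unit-rate Poisson process on $(t_0,\infty)\times\X\times[0,\nu]$, independent of the history. Accept an atom $(t,x,z)$ as an event if $z\leq\lambda_t(x)$. This decision involves only the events in $(t-1,t)$ within distance $1$ of $x$. Consider chains of $k$ atoms that start next to $(t,x)$, decrease in time and have spatial steps of length at most $1$. Their expected number is at most $(C\nu(t-t_0))^k/k!$. So each decision depends on finitely many earlier ones, and the rule defines a unique process, which is a solution. Conversely, by Poisson embedding (\cite{BM,Mas}), every solution has this form on an enlarged probability space.

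(ii) In its own filtration, the restriction of $N$ to $B$ has an intensity $\tilde\lambda\leq\nu$. By \cite{Jac}, its density is $\prod_{N\cap B}(\tilde\lambda/\nu)\exp\int_B(\nu-\tilde\lambda)$, which is at most $e^{\nu|B|}$.

(iii) By (ii), weak$^*$ compactness in $L^\infty(\mathrm{Poi})$ and a diagonal argument, the densities converge on every bounded box along a subsequence. The limits are consistent and define a point process without simultaneous events. If $\varphi$ is bounded, local, predictable and of bounded support, then both sides of \eqref{comp} are expectations of local functions in $L^1(\mathrm{Poi})$. So \eqref{comp} passes to the limit. A monotone class argument extends it to all predictable $\varphi\geq0$.

(iv) Drive two entire solutions by the same $\Pi$ from time $-n$ onwards. They agree after the first unit time interval without atoms. The probability that such an interval occurs before time $-n/2$ tends to $1$.
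\end{proof}

\section*{Appendix B: Relegated proof of Section~\ref{sec:high}}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
Fix a cube $B$, and let $\mathcal I$ record which of the other cubes are good. By sequential coupling, it suffices to show that $\P(B\text{ is not good}\mid\mathcal I)\to0$ as $\nu\to\infty$, uniformly in $L$ and in the conditioning. We show that the nearby cubes are not too crowded, and that adding points to $B$ is then not too costly. Constants do not depend on $\nu$ or $L$, and $\nu\geq\max(k,3)$.

\emph{Step 1: the nearby cubes.} Let $n_{B'}$ be the number of points in a cube $B'\neq B$. Adding a point does not increase $Z$. So, given $X$ outside $B'$, we have
\[
(j+1)\P(n_{B'}=j+1)\leq\nu\,\P(n_{B'}=j).
\]
Summing over $j\geq k$ shows that the conditional mean of $n_{B'}$ is at most $k+\nu$, also when we condition on whether $B'$ is good. Hence $\E[n_{B'}\mid\mathcal I]\leq2\nu$. At most a constant number $m_0$ of cubes $B'\neq B$ lie within distance $1$ of $B$. With conditional probability at least $1-2m_0\nu^{-1/2}$, they contain at most $\nu^{3/2}$ points in total. From now on, fix a configuration $X'$ outside $B$ with this property.

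\emph{Step 2: phases within one cube.} Consider $m\geq1$ phases with density proportional to $e^{-JH}$, where
\[
H:=\sum_{i<i'}\big(1-\cos2\pi(\theta_i-\theta_{i'})\big).
\]
Write $\sum_ie^{2\pi\ii\theta_i}=\rho e^{2\pi\ii\bar\theta}$ with $\rho\geq0$. Since $1-\cos2\pi\theta\geq8|\theta|^2$,
\[
H=\frac{m^2-\rho^2}2\geq\frac m2(m-\rho)\geq4m\sum_i|\theta_i-\bar\theta|^2 .
\]
Approximating $\bar\theta$ by one of $m$ equally spaced values gives $\int e^{-JH/2}\leq me^{2J}(\pi/(Jm))^{m/2}$. Restricting all phases to $[0,m^{-1/2}]$ gives $\int e^{-JH}\geq m^{-m/2}e^{-\pi^2Jm}$. So $e^{JH/2}$ has mean at most $C^m$, and by Jensen's inequality $H$ has mean at most $Cm$. Hence $\sum_i|\theta_i-\bar\theta|^2\leq C$ with probability at least $1/2$.

By rotation invariance, $\bar\theta$ is uniform and independent of this event. Put $\epsilon:=\nu^{-3/4}$. If $m\leq\nu^{3/2}$, then $m\epsilon^2\leq1$. Requiring also $|\bar\theta|\leq\epsilon$, we get
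\begin{equation}\label{aligned}
\P\Big(\sum_i|\theta_i|^2\leq C\Big)\geq\epsilon .
\end{equation}

\emph{Step 3: adding points.} Let $Y\subset B$ have $j$ points. The ratio $Z(X'\cup Y)/Z(X')$ is the expectation, over the phases of $X'$, of
\[
\Phi:=\int\exp\Big(-\sum_{\substack{\{x,y\}\subset X'\cup Y\\\{x,y\}\cap Y\neq\emptyset}}W(x-y)g(\theta_x-\theta_y)\Big)\prod_{y\in Y}\dd\theta_y .
\]
Expanding the exponential shows that $\Phi$ is a nonnegative combination of cosines. By (G), its expectation does not increase if we keep only the coupling $J\cos2\pi(\theta_x-\theta_y)$ between points of $X'$ in the same cube. The cubes are then independent. With probability at least $\epsilon^{m_0}$, the event in \eqref{aligned} holds in all cubes within distance $1$ of $B$. On this event, restrict the integral to $|\theta_y|\leq\epsilon$ for $y\in Y$. Since $g(\theta)\leq C|\theta|^2$ and $\nu^{3/2}\epsilon^2=1$, the sum in the exponent is then at most $Cj^2$. Thus
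\[
Z(X'\cup Y)\geq e^{-Cj^2}\epsilon^{m_0+j}Z(X').
\]
We also have $Z(X'\cup Y)\leq Z(X')$ for all $Y$, and $(b/2)^d\leq|B|\leq1$. Therefore
\[
\frac{\P(n_B<k\mid X')}{\P(n_B=j\mid X')}\leq\frac{k\nu^k\,j!\,e^{Cj^2}}{(\nu|B|)^j\,\epsilon^{m_0+j}}\leq C_{j,k}\,\nu^{k+3m_0/4-j/4}.
\]
For $j=4k+3m_0+4$, this gives $\P(n_B<k\mid X')\leq C_{j,k}/\nu$. Together with Step~1, this proves the lemma.
\end{proof}

\end{document}
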